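\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\sob}{\mathrm W}
\newcommand{\leb}{\mathrm L}
\newcommand{\con}{\mathrm C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\HH}{\mathscr H}
\newcommand{\LL}{\mathscr L}
\newcommand{\En}{\mathscr I}
\newcommand{\Ad}{\mathscr A}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
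\title[Failure of the Euler--Lagrange system]{Failure of the Euler--Lagrange system\\ in three-dimensional nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that energy minimizers in nonlinear elasticity need not satisfy the weak Euler--Lagrange system, that their Jacobians need not be bounded away from zero, and that the Lavrentiev phenomenon occurs in the pure displacement problem. The examples concern homogeneous, isotropic, polyconvex materials, a smooth body diffeomorphic to a ball, and the boundary values of a smooth diffeomorphism.
\end{abstract}
\tableofcontents

\section{Introduction}\label{sec:intro}
The equilibria of a homogeneous hyperelastic body $\Omega\subset\R^3$ are commonly sought as minimizers of the stored energy
\begin{equation}\label{eq:energy}
\En[y;\Omega]:=\int_\Omega W(\nabla y)\dd x,\qquad y\colon\Omega\to\R^3 .
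\end{equation}
Matter should neither be inverted nor be crushed at finite cost. One therefore puts $W(F)=+\infty$ if $\det F\le0$ and requires $W(F)\to\infty$ as $\det F\searrow0$. We consider energies of Ogden type. Given exponents
\begin{equation}\label{eq:exponents}
p>3,\qquad q>2,\qquad \tfrac p2\le q\le p,\qquad s>0,
\end{equation}
we say that $W$ is \emph{of type $(p,q,s)$} if $W(F)=W_0(F)+h(\det F)$ for $\det F>0$, where $W_0\in\con^1(\R^{3\times3})$ is polyconvex, $h\in\con^1((0,\infty))$ is convex, both are non-negative, and
\begin{equation}\label{eq:growth}
\begin{split}
\lambda(|F|^p+|\cof F|^q)-\Lambda&\le W_0(F)\le\Lambda(1+|F|^p+|\cof F|^q),\\
\lambda t^{-s}-\Lambda&\le h(t)\le\Lambda(1+t^{-s}+t^{p/3})
\end{split}
\end{equation}
for some $0<\lambda\le\Lambda$ and all $F\in\R^{3\times 3}$, $t>0$. An example of type $(6,3,\frac54)$ is
\begin{equation}\label{eq:model}
W(F)=|F|^6+\tfrac{216}{5}(\det F)^{-5/4}.
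\end{equation}
It is real analytic, frame-indifferent, isotropic and strongly elliptic, and it is minimal exactly on $\mathrm{SO}(3)$.

Let $\Omega$ be a bounded Lipschitz domain, and let $y_0$ be an orientation-preserving $\con^\infty$-diffeomorphism of $\R^3$. The pure displacement problem is
\begin{equation}\label{eq:problem}
\text{to minimize }\En[-;\Omega]\text{ over }\Ad:=\{y\in y_0+\sob^{1,p}_0(\Omega;\R^3)\colon\ \En[y;\Omega]<\infty\}.
\end{equation}
By Ball's theorem \cite{Ba77}, minimizers exist. Every $y\in\Ad$ is continuous and, by \cite{Ba81}, injective almost everywhere. Thus there is no cavitation, and the non-interpenetration condition of Ciarlet and Ne\v cas \cite{CN87} holds automatically.

The existence theory does not say whether minimizers are in equilibrium, that is, whether
\begin{equation}\label{eq:EL}
\int_\Omega\D W(\nabla y):\nabla\varphi\dd x=0\qquad\text{for all }\varphi\in\con_c^\infty(\Omega;\R^3).
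\end{equation}
The usual derivation is unavailable because $y+t\varphi$ may have infinite energy for every $t\ne0$. We show that \eqref{eq:EL} can in fact fail, and begin by recalling the context.

\subsection{Equilibrium, compression and the Lavrentiev phenomenon}\label{sec:known}
The following three questions are Problems 4, 5 and 6 in Ball's list \cite{Ba02}.
\begin{itemize}
\item Can the Lavrentiev phenomenon occur under growth conditions that make all deformations of finite energy continuous?
\item Do minimizers satisfy \eqref{eq:EL} under reasonable growth conditions?
\item Under such conditions, is $\det\nabla y$ bounded away from zero for minimizers?
\end{itemize}
The first has an affirmative answer when only part of the boundary is fixed. Foss, Hrusa and Mizel \cite{FHM03} obtained a gap in the plane, caused by a singularity at a boundary point. Almi, Kr\"omer and Molchanova \cite{AKM24} obtained gaps in two and three dimensions, caused by the constraint of global injectivity on bodies with a free boundary.

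As to the other two, minimizers satisfy two weaker conservation laws \cite{BOP91,Ba02}, and both answers are affirmative after adding a suitable second gradient term to the energy, see Healey and Kr\"omer \cite{HK09}. Planar solutions with degenerate Jacobian are known for boundary data that cover a circle twice \cite{BOP91,BY08}. To the best of our knowledge, all three questions have remained open for \eqref{eq:problem}.

For $y\in\Ad$, let $Z_y$ be the set of points with at least two preimages in $\overline\Omega$. Our main result reads as follows.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $W$ be of type $(p,q,s)$ with
\begin{equation}\label{eq:threshold}
s<\frac p{p-2},
\end{equation}
and let $L>1$. Then there exist a smooth bounded domain $\Omega\subset\R^3$, with $\overline\Omega$ diffeomorphic to a closed ball, and an orientation-preserving $\con^\infty$-diffeomorphism $y_0$ of $\R^3$ such that $\min_\Ad\En[-;\Omega]\le\frac1L$, and such that every $y\in\Ad$ with $\En[y;\Omega]\le L$ has the following properties.
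\begin{enumerate}
\item\label{it:a} $\HH^1(Z_y)>0$. In particular, $y$ is not injective.
\item\label{it:b} $\operatorname{ess\,inf}_K\det\nabla y=0$ for some compact set $K\subset\Omega$.
\item\label{it:c} If $s>\frac1{q-2}$, then $\D W(\nabla y)\notin\leb^1_\loc(\Omega;\R^{3\times3})$.
\item\label{it:d} If $s>1$, then $y\notin\sob^{1,r}_\loc(\Omega;\R^3)$ for every $r>\frac{4s}{s-1}$.
\end{enumerate}
In particular, if $\frac1{q-2}<s<\frac p{p-2}$, then \emph{no minimizer satisfies \eqref{eq:EL}}.
\end{theorem}

Note that \eqref{eq:EL} presupposes the local integrability of the stress, which \ref{it:c} denies. The failure thus takes place in the interior of the body. All four conclusions apply to the energy \eqref{eq:model}, so the second and third questions have negative answers for it. Since $y_0$ is itself a smooth competitor of finite energy, we also obtain an answer to the first.

\begin{corollary}\label{cor:lav}
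In the situation of Theorem \ref{thm:main},
\[
\min_{\Ad}\En[-;\Omega]\le\tfrac1L<L\le\inf\{\En[y;\Omega]\colon y\in\Ad\text{ is injective on }\overline\Omega\}<\infty .
\]
If $s>1$, the same holds with `injective' replaced by `locally Lipschitz in $\Omega$'.
\end{corollary}

For $q=p$, condition \eqref{eq:threshold} is the threshold for the collapse in \ref{it:a}, up to the endpoint.

\begin{corollary}\label{cor:sharp}
Let $W$ be of type $(p,p,s)$ with $s>\frac p{p-2}$. Then $\HH^1(Z_y)=0$ for all $\Omega$ and $y_0$ as in \eqref{eq:problem} and all $y\in\Ad$.
\end{corollary}

Finally, no information about the material on a bounded range of strains can exclude these phenomena. Put $\mathcal O:=\R^{3\times3}\times\R^{3\times3}\times(0,\infty)$.

\begin{corollary}\label{cor:any}
Let $W_*(F)=G(F,\cof F,\det F)$, where $G\in\con^1(\mathcal O)$ is non-negative, convex, and tends to $+\infty$ at every point of $\partial\mathcal O$. Let $\mathcal K\subset\{\det>0\}$ be compact. Then there is an energy $W$ with $W=W_*$ on $\mathcal K$ to which all of \ref{it:a}--\ref{it:d} apply. It is frame-indifferent or isotropic if $W_*$ is.
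\end{corollary}

\begin{remark}\label{rem:scope}
The domain in Theorem \ref{thm:main} is not convex, and it depends on $W$ and $L$. We do not decide whether \eqref{eq:EL} holds on convex domains, or for $s$ outside the range stated in the theorem. In particular, we make no assertion on energies that penalize compression so strongly that every $y\in\Ad$ is a homeomorphism. On the other hand, the proofs of \ref{it:a} and \ref{it:b} do not use the lower bound on $h$ in \eqref{eq:growth}. They therefore also cover $h(t)=t-\log t$.
\end{remark}

\subsection{Organization of the paper}
Notation and background are collected in \S\ref{sec:prelim}. In \S\ref{sec:outline} we discuss earlier constructions, including the one by Gmeineder \cite{Gm26}, and describe the proof. A singular deformation of finite energy is built in \S\ref{sec:Y}. In \S\ref{sec:min} we show that its boundary values force all minimizers to be singular, and we prove the results stated above.

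\section{Preliminaries}\label{sec:prelim}
\subsection{General notation}
Matrices carry the Frobenius norm, and $\cof F=(\det F)F^{-\top}$ for invertible $F$. We write $\LL^n$ and $\HH^n$ for Lebesgue and Hausdorff measure, and $B_r(z)$ for open balls in $\R^3$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of the point under consideration, and $a\approx b$ means $a\lesssim b\lesssim a$.

\subsection{Sobolev deformations}\label{sec:sobolev}
Let $\Omega$ and $y_0$ be as in \eqref{eq:problem}, and let $y\in\Ad$. We always take the continuous representative and extend it by $y_0$. Then $y\in\sob^{1,p}_\loc(\R^3;\R^3)$ is proper and $\det\nabla y>0$ a.e. Since $p>3$, the area formula
\begin{equation}\label{eq:area}
\int_{\R^3}f\det\nabla y\dd x=\int_{\R^3}\sum_{x\in y^{-1}(z)}f(x)\dd z
\end{equation}
holds for Borel functions $f\ge0$, see \cite{MM73}. Moreover, the Piola identity and smooth approximation give
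\begin{equation}\label{eq:piola}
\int_{\R^3}\phi\,(\dv\Psi)(y)\det\nabla y\dd x=-\int_{\R^3}\Psi(y)\cdot\big((\cof\nabla y)\nabla\phi\big)\dd x
\end{equation}
for $\phi\in\con_c^\infty(\R^3)$ and $\Psi\in\con^\infty(\R^3;\R^3)$. The next lemma goes back to \cite{Ba81}. We include the short proof.

\begin{lemma}\label{lem:inverse}
The set $Z_y$ is $\sigma$-compact and $\LL^3(Z_y)=0$. Every $z\in\R^3\setminus Z_y$ has exactly one preimage $g(z)\in\R^3$, and $g$ is continuous on $\R^3\setminus Z_y$.
\end{lemma}
\begin{proof}
Given $\psi\in\con_c^\infty(\R^3)$, choose $\Psi$ with $\dv\Psi=\psi$, and choose $\phi$ equal to $1$ near $\overline\Omega\cup y_0^{-1}(\operatorname{spt}\psi)$. The right-hand side of \eqref{eq:piola} is then the same for $y$ and $y_0$, so that $\int\psi(y)\det\nabla y\dd x=\int\psi\dd z$. By \eqref{eq:area}, almost every point has exactly one preimage. The image of the proper map $y$ is closed, and hence $y$ is onto.

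The open set $\Omega\cap y^{-1}(y_0(\R^3\setminus\overline\Omega))$ is mapped to points with several preimages, hence into a null set. By \eqref{eq:area} it is empty. Thus $Z_y$ is precisely the set of points with several preimages in $\R^3$. It is the union over $i\in\mathbb N$ of the compact sets of points with two preimages in $\overline\Omega$ at distance at least $\frac1i$. The continuity of $g$ follows from the continuity and properness of $y$.
\end{proof}

We also use three standard facts on Sobolev functions and measures; see, e.g., \cite{EG92} for background.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $N\subset\R$ is Borel, $T(t):=\LL^1(N\cap(0,t))$ and $f\in\sob^{1,1}_\loc$ is non-negative, then $\nabla(T\circ f)=\mathbf 1_N(f)\nabla f$ a.e.
\item\label{S2} If $v\in\sob^{1,m}(\R^3)$ with $m>2$ and $z\in\R^3$, then Morrey's inequality on spheres gives, for a.e.\ $r>0$,
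\[
\big(\operatorname{ess\,osc}_{\partial B_r(z)}v\big)^m\le C(m)\,r^{m-2}\int_{\partial B_r(z)}|\nabla v|^m\dd\HH^2 .
\]
\item\label{S3} If $f\in\leb^1(\R^3)$, then $r^{-1}\int_{B_r(z)}|f|\dd x\to0$ as $r\searrow0$ for $\HH^1$-a.e.\ $z$.
\end{enumerate}

\subsection{Differential topology}
We need one result, the disc theorem.
\begin{lemma}[{\cite{Pa60}, \cite[Chapter 8, Theorem 3.1]{Hi76}}]\label{lem:disc}
If $\iota_1,\iota_2$ are orientation-preserving smooth embeddings of a closed three-dimensional ball into $\Sp^3$, then $\iota_2=\Phi\circ\iota_1$ for some orientation-preserving diffeomorphism $\Phi$ of $\Sp^3$.
\end{lemma}

\section{Previous approaches and outline of the proof of Theorem \ref{thm:main}}\label{sec:outline}
\subsection{Available constructions of singular minimizers}
For one-dimensional problems with explicit dependence on $x$ and $y$, Ball and Mizel \cite{BM85} found minimizers that violate the Euler--Lagrange equation. For autonomous convex integrals, singular minimizers were constructed by \v Sver\'ak and Yan \cite{SY02} and by Mooney and Savin \cite{MS16}, among others. These are weak solutions, and their minimality is deduced from this fact by convexity.

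Related to ours is the recent construction of Gmeineder \cite{Gm26} for $\mu$-elliptic integrals of linear growth. He places the singularity on a hypersurface and uses the separated ansatz $a(x_1)\operatorname{sgn}(x_2)|x_2|^r$, to which a jump is added. Finiteness of the energy then reduces to a one-dimensional integral, and this produces the threshold $\mu>3$. The integrand is obtained from a model by cutting off the domain of its Fenchel conjugate. The singular map is finally shown to be minimal for its own boundary values by means of a continuous solenoidal stress.

Our ansatz and choice of boundary values are similar, and we use his dual cut-off for Corollary \ref{cor:any}. The last step has no analogue here, since our stress will not even be integrable.

\subsection{Strategy in the proof of Theorem \ref{thm:main}}
The following computation serves as motivation only. Let $\frac12<k\le1$, and consider the vectorial version
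\begin{equation}\label{eq:ansatz}
Y(x)=\big(|x_3|^k a^\pm(x_1),\,x_2\big)\qquad\text{for }\pm x_3>0
\end{equation}
of the separated ansatz, where $a^\pm$ are planar curves transversal to the rays from the origin. This map crushes the wall $\{x_3=0\}$ onto a line. Maps that pinch a line or a cross-section also appear in \cite{Ba81,AKM24}. Near the wall,
\[
|\nabla Y|\approx|\cof\nabla Y|\approx|x_3|^{k-1},\qquad\det\nabla Y\approx|x_3|^{2k-1}.
\]
The energy is thus finite if and only if
\begin{equation}\label{eq:k}
p(1-k)<1\qquad\text{and}\qquad s(2k-1)<1 ,
\end{equation}
and such an exponent $k$ exists precisely under \eqref{eq:threshold}. The part $h'(\det\nabla Y)\cof\nabla Y$ of the stress has size $|x_3|^{-k-s(2k-1)}$. If $s>\frac1{p-2}$, it is non-integrable for every $k$ allowed by \eqref{eq:k}.

A flat crushed wall can be reopened, so we must arrange the walls in a way that prevents this. We use Bing's monotone map of $\Sp^3$ \cite{Bi62}, which sends two linked circles to two points and is not a uniform limit of homeomorphisms. Kangasniemi and Onninen \cite{KO22} realized Bing's example as a Sobolev map of finite distortion. We use none of their estimates. Instead, we build a realization with the profile \eqref{eq:ansatz} along its singular set $\Sigma$, which has finite energy in the whole range \eqref{eq:threshold}.

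The complement of $\Sigma$ is an open cell. Hence $\Sigma$ has arbitrarily thin neighbourhoods $\Omega$ that are smooth balls, and on $\partial\Omega$ the map $Y$ agrees with a diffeomorphism. Since $p>3$, every competitor of bounded energy is uniformly close to $Y$ if $\Omega$ is thin. It then inherits a topological obstruction from $Y$, which forces $\HH^1(Z_y)>0$. On the other hand, a locally integrable stress would put the inverse deformation locally in $\sob^{1,m}$ for some $m>2$, and this forces $\HH^1(Z_y)=0$. The last step is in the spirit of the work of Ball \cite{Ba81} and \v Sver\'ak \cite{Sv88} on inverses.

\section{Construction of the singular deformation $Y$}\label{sec:Y}
Throughout, assume \eqref{eq:exponents} and \eqref{eq:threshold}. As \eqref{eq:threshold} is equivalent to $1-\frac1p<\frac12(1+\frac1s)$, we may fix $k\in(\frac12,1)$ with \eqref{eq:k}.

We first construct a map from the torus onto the sphere. On $Q:=(-1,1)^2$, put
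\[
\gamma(\xi):=\frac1{1-\xi_1^2}+\frac1{1-\xi_2^2}\ge2,\qquad d:=\frac1\gamma,\qquad\zeta(\xi):=\gamma(\xi)^k\,\xi .
\]
Note that $d\approx\operatorname{dist}(\cdot,\partial Q)$. Let $\Pi\colon\R^2\to\Sp^2\setminus\{\mathbf n\}$ be the inverse of the stereographic projection from the north pole $\mathbf n$. Define $\omega:=\Pi\circ\zeta$ on $Q$ and $\omega:=\mathbf n$ on $\partial Q$. In the chart $\zeta/|\zeta|^2$ around $\mathbf n$, this map reads $d^k\xi/|\xi|^2$, which is the profile in \eqref{eq:ansatz}.

\begin{lemma}\label{lem:omega}
The map $\omega$ is continuous on the torus $\mathbb T^2$ obtained by identifying opposite sides of $\overline Q$. It is a $\con^\infty$-diffeomorphism of $Q$ onto $\Sp^2\setminus\{\mathbf n\}$, and its differential and Jacobian satisfy
\begin{equation}\label{eq:omega}
|\D\omega|\lesssim d^{\,k-1},\qquad J\omega\approx d^{\,2k-1}\qquad\text{on }Q .
\end{equation}
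\end{lemma}
\begin{proof}
The map $\zeta$ preserves rays from the origin, and along each of them $|\zeta|$ increases strictly from $0$ to $\infty$. So $\zeta\colon Q\to\R^2$ is bijective. Also $|\zeta|\to\infty$ at $\partial Q$, which gives the continuity of $\omega$. Next,
\[
\nabla\zeta=\gamma^k\Big(\mathrm{Id}+k\,\frac{\xi\otimes\nabla\gamma}\gamma\Big),\qquad\det\nabla\zeta=\gamma^{2k}\Big(1+k\,\frac{\xi\cdot\nabla\gamma}\gamma\Big).
\]
With $\gamma_i:=(1-\xi_i^2)^{-1}$, we have $|\nabla\gamma|\le2\gamma^2$ and $\xi\cdot\nabla\gamma=2\sum_i(\gamma_i^2-\gamma_i)\ge\gamma^2-2\gamma$. Since $1+k(\gamma-2)\ge\frac k2\gamma$, it follows that
\[
|\nabla\zeta|\lesssim\gamma^{k+1},\qquad\det\nabla\zeta\approx\gamma^{2k+1}.
\]
In particular, $\zeta$ is a diffeomorphism. Finally, $\Pi$ is conformal with factor $2/(1+|\zeta|^2)\approx\gamma^{-2k}$, and \eqref{eq:omega} follows.
\end{proof}

We now regard the source sphere $\Sp^3$ as a subset of $\mathbb C^2$ and parametrize it by
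\[
X(t,\xi):=\big(\cos t\,\mathrm e^{\mathrm i\pi\xi_1},\ \sin t\,\mathrm e^{\mathrm i\pi\xi_2}\big),\qquad t\in[0,\tfrac\pi2],\ \xi\in\mathbb T^2 .
\]
The values $t=0$ and $t=\frac\pi2$ give two linked circles, and $X$ maps $(0,\frac\pi2)\times\mathbb T^2$ diffeomorphically onto their complement. Put
\begin{equation}\label{eq:M}
M:=X\big((0,\tfrac\pi2)\times Q\big),\qquad\Sigma:=\Sp^3\setminus M .
\end{equation}
Then $M$ is diffeomorphic to $\R^3$. The compact set $\Sigma$ consists of the points $(x_1,x_2)\in\Sp^3$ with $x_1\in[-1,0]$ or $x_2\in[-1,0]$. It is therefore contained in the union of two great $2$-spheres.

We regard the target sphere as a subset of $\R\times\R^3$. Define a homeomorphism $\vartheta\colon[0,\frac\pi2]\to[0,\pi]$ by $\tan\frac{\vartheta(t)}2=(\tan t)^k$, and let
\begin{equation}\label{eq:Y}
\boxed{\;Y(X(t,\xi)):=\big(\cos\vartheta(t),\ \sin\vartheta(t)\,\omega(\xi)\big).\;}
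\end{equation}
Since $\sin\vartheta$ vanishes at both endpoints, $Y\colon\Sp^3\to\Sp^3$ is well-defined and continuous. It maps $\Sigma$ onto the arc $\Gamma:=\{(\cos\theta,\sin\theta\,\mathbf n)\colon0\le\theta\le\pi\}$. By Lemma \ref{lem:omega}, it maps $M$ diffeomorphically onto $\Sp^3\setminus\Gamma$.

Fix $x_\infty\in M$. We identify the source and the target with $\R^3\cup\{\infty\}$ by stereographic projection from $x_\infty$ and $Y(x_\infty)$, respectively. The projections are chosen such that $Y|_M$ preserves orientation. Then $Y^{-1}(\infty)=\{\infty\}$, the set $\Sigma\subset\R^3$ is compact with $\LL^3(\Sigma)=0$, and $Y$ restricts to a continuous map $\R^3\to\R^3$.

\begin{proposition}[Finite energy]\label{prop:energy}
We have $Y\in\sob^{1,p}_\loc(\R^3;\R^3)$, $\det\nabla Y>0$ on $\R^3\setminus\Sigma$, and $W(\nabla Y)\in\leb^1_\loc(\R^3)$.
\end{proposition}
\begin{proof}
The stereographic charts are conformal, with factors bounded above and below on compact subsets of $\R^3$. We may therefore estimate in the round metrics. With $e:=\sin t\cos t$, we have
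\[
\sin\vartheta=\frac{2e^k}{(\cos t)^{2k}+(\sin t)^{2k}}\approx e^k,\qquad\vartheta'=\frac{k\sin\vartheta}e\approx e^{k-1}.
\]
The volume element of the source is $\pi^2e\dd t\dd\xi$, and
\[
\partial_t,\qquad(\pi\cos t)^{-1}\partial_{\xi_1},\qquad(\pi\sin t)^{-1}\partial_{\xi_2}
\]
is an orthonormal frame on $M$. Let $c_0,c_1,c_2$ be its image under $\D Y$. Then $c_0$ is orthogonal to $c_1$ and $c_2$. By \eqref{eq:omega} and $\min\{\sin t,\cos t\}\ge e$,
\[
|c_0|\approx e^{k-1},\qquad|c_1|+|c_2|\lesssim(ed)^{k-1},\qquad|c_1\wedge c_2|=\frac{\sin^2\vartheta\,J\omega}{\pi^2e}\approx(ed)^{2k-1}.
\]
Since $\frac12<k<1$ and $e,d\le1$, we obtain
\begin{equation}\label{eq:bounds}
|\D Y|+|\cof\D Y|\lesssim e^{2k-2}d^{\,k-1},\qquad\det\D Y\approx e^{3k-2}d^{\,2k-1}\ge(ed)^{2k-1}.
\end{equation}
The integral of $e^ad^{\,b}$ with respect to $e\dd t\dd\xi$ is finite whenever $a>-2$ and $b>-1$. Hence \eqref{eq:k} and \eqref{eq:bounds} show that
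\[
|\D Y|^p+|\cof\D Y|^p+(\det\D Y)^{-s}
\]
is integrable on $M$. As $q\le p$ and $(\det F)^{p/3}\le|F|^p$, the upper bounds in \eqref{eq:growth} give $W(\nabla Y)\in\leb^1_\loc(\R^3)$.

Lastly, $\Sigma\subset\R^3$ lies in the union of two spheres or planes, so almost every line parallel to a coordinate axis meets it in a finite set. Since $Y$ is continuous, smooth off $\Sigma$, and has locally $p$-integrable gradient, it is locally absolutely continuous on almost all such lines. Thus $Y\in\sob^{1,p}_\loc$.
\end{proof}

The second property of $Y$ is topological. For $|\tau|\le\frac12$, let $S_\tau:=\{(z_0,z')\in\Sp^3\colon z_0=\tau\}$ be the corresponding latitude sphere in the target.

\begin{proposition}[Obstruction]\label{prop:obstruction}
Let $|\tau|\le\frac12$. There is no continuous map $g\colon S_\tau\to\Sp^3$ such that $|Y(g(z))-z|<\frac12$ for all $z\in S_\tau$, the distance being taken in $\R\times\R^3$.
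\end{proposition}
\begin{proof}
Suppose that $g$ exists, and write $Y=(Y_0,Y')$. On $S_\tau$ we have $|z'|>\frac12$, and so the segment from $z'$ to $Y'(g(z))$ avoids the origin. Therefore
\[
f\colon S_\tau\to\Sp^2,\qquad f(z):=\frac{Y'(g(z))}{|Y'(g(z))|},
\]
is well-defined and homotopic to the homeomorphism $z\mapsto z'/|z'|$. In particular, $f$ is not null-homotopic.

On the other hand, $Y'$ vanishes on the two linked circles, so that $g$ avoids them. Hence $g(z)=X(t(z),\xi(z))$ with a continuous map $\xi\colon S_\tau\to\mathbb T^2$, and $f=\omega\circ\xi$ by \eqref{eq:Y}. Since $S_\tau$ is simply connected, $\xi$ lifts to $\R^2$ and is null-homotopic. So $f$ is null-homotopic, a contradiction.
\end{proof}

\section{Singularity of minimizers}\label{sec:min}
\subsection{The domain and the boundary values}
Choose an orientation-preserving diffeomorphism $\Xi\colon\R^3\to M$ with $\Xi(0)=x_\infty$, and put
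\begin{equation}\label{eq:Omega}
K_j:=\Xi\big(\overline{B_j(0)}\big),\qquad\Omega_j:=\Sp^3\setminus K_j,\qquad j\in\mathbb N .
\end{equation}
Since $x_\infty$ is an interior point of $K_j$, the sets $\Omega_j$ are bounded open subsets of $\R^3$ with smooth boundary. They decrease to $\Sigma$, and so $\LL^3(\Omega_j)\to0$.

\begin{lemma}\label{lem:data}
The set $\overline{\Omega_j}$ is diffeomorphic to a closed ball. Moreover, there is an orientation-preserving $\con^\infty$-diffeomorphism $y_0^j$ of $\R^3$ with $y_0^j=Y$ on $\R^3\setminus\Omega_j$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:disc}, some diffeomorphism of $\Sp^3$ maps $K_j$ onto a closed hemisphere. It maps $\overline{\Omega_j}$ onto the opposite one.

Next, the restrictions of $\Xi$ and $Y\circ\Xi$ to $\overline{B_j(0)}$ are orientation-preserving smooth embeddings. Lemma \ref{lem:disc} gives an orientation-preserving diffeomorphism of $\Sp^3$ that agrees with $Y$ on $K_j$. It fixes $\infty$, and we let $y_0^j$ be its restriction to $\R^3$.
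\end{proof}

Let $\Ad_j$ be the class \eqref{eq:problem} for $\Omega_j$ and $y_0^j$. By Proposition \ref{prop:energy}, we have $Y\in\Ad_j$ and
\begin{equation}\label{eq:small}
\min_{\Ad_j}\En[-;\Omega_j]\le\int_{\Omega_j}W(\nabla Y)\dd x\to0\qquad\text{as }j\to\infty .
\end{equation}

\begin{proposition}\label{prop:collapse}
Let $L>1$. For all sufficiently large $j$, every $y\in\Ad_j$ with $\En[y;\Omega_j]\le L$ satisfies $\HH^1(Z_y)>0$.
\end{proposition}
\begin{proof}
The map $y-Y\in\sob^{1,p}(\R^3;\R^3)$ vanishes outside $\Omega_j$. By \eqref{eq:growth} and $h\ge0$,
\[
\|\nabla(y-Y)\|_{\leb^p(\R^3)}\le\Big(\frac{L+\Lambda\LL^3(\Omega_1)}\lambda\Big)^{1/p}+\|\nabla Y\|_{\leb^p(\Omega_1)} .
\]
Every point lies within distance $\LL^3(\Omega_j)^{1/3}$ of $\R^3\setminus\Omega_j$. Morrey's inequality thus gives
\[
\|y-Y\|_{\leb^\infty(\R^3)}\le C\,\LL^3(\Omega_j)^{\frac13-\frac1p},
\]
with $C$ independent of $j$ and $y$. We take $j$ so large that the right-hand side is less than $\frac14$. Since the inverse stereographic projection is $2$-Lipschitz, $y$ extends to a continuous map $\Sp^3\to\Sp^3$ with $y^{-1}(\infty)=\{\infty\}$ and $|y-Y|<\frac12$ in $\R\times\R^3$.

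Suppose that $\HH^1(Z_y)=0$. The height $z_0$ is a Lipschitz function in the stereographic chart, so it maps $Z_y$ to a null set. Hence $S_\tau\cap Z_y=\emptyset$ for some $|\tau|\le\frac12$. By Lemma \ref{lem:inverse}, $y$ maps the compact set $y^{-1}(S_\tau)$ bijectively onto $S_\tau$. The inverse $g$ of this bijection is continuous, and
\[
|Y(g(z))-z|=|Y(g(z))-y(g(z))|<\tfrac12\qquad\text{for all }z\in S_\tau .
\]
This contradicts Proposition \ref{prop:obstruction}.
\end{proof}

\subsection{The inverse deformation}
In this subsection, $\Omega$ and $y_0$ are arbitrary data as in \eqref{eq:problem}, and \eqref{eq:threshold} is not assumed. It is essential that the hypothesis of the next result is only local in $\Omega$.

\begin{proposition}\label{prop:length}
Let $y\in\Ad$, and suppose that for some $m\in(2,3)$
\begin{equation}\label{eq:Em}
E_m:=\frac{|\cof\nabla y|^m}{(\det\nabla y)^{m-1}}\in\leb^1_\loc(\Omega).
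\end{equation}
Then $\HH^1(Z_y)=0$.
\end{proposition}
\begin{proof}
Let $g$ be as in Lemma \ref{lem:inverse}. We divide the proof into three steps.

\emph{Step 1. Localized inverses.} Let $\phi\in\con_c^\infty(\Omega)$ and $v_\phi:=\phi\circ g$. This function is bounded and vanishes outside a compact set. For $\Psi\in\con_c^\infty(\R^3;\R^3)$, formulas \eqref{eq:area} and \eqref{eq:piola} give
\[
\int_{\R^3}v_\phi\dv\Psi\dd z=-\int_{\R^3}\Psi(y)\cdot\big((\cof\nabla y)\nabla\phi\big)\dd x=-\int_{\R^3}\Psi\cdot\Big(\frac{(\cof\nabla y)\nabla\phi}{\det\nabla y}\Big)\circ g\dd z .
\]
This identifies $\nabla v_\phi$. Another application of \eqref{eq:area} yields
\[
\int_{\R^3}|\nabla v_\phi|^m\dd z\le\int_\Omega E_m|\nabla\phi|^m\dd x<\infty .
\]
Hence $v_\phi\in\sob^{1,m}(\R^3)$.

\emph{Step 2. Images of balls.} Let $V\subset\R^3$ be an open ball and $z\in y(V)$. We claim that there is $r_0>0$ such that
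\begin{equation}\label{eq:meets}
\HH^2\big(y(V)\cap\partial B_r(z)\big)>0\qquad\text{for a.e. }r\in(0,r_0).
\end{equation}
The function $f:=|y-z|$ is continuous on $V$ and vanishes somewhere. It does not vanish identically, since $\det\nabla y>0$ a.e. So $[0,r_0]\subset f(V)$ for some $r_0>0$.

Let $N$ be the set of $r\in(0,r_0)$ for which the measure in \eqref{eq:meets} is zero. It is a Borel set, because $y(V)$ is $\sigma$-compact. By polar coordinates, $y(V\cap f^{-1}(N))$ is an $\LL^3$-null set. By \eqref{eq:area}, so is $V\cap f^{-1}(N)$. With $T$ as in \ref{S1}, we obtain $\nabla(T\circ f)=0$ a.e.\ in $V$. The continuous function $T\circ f$ is therefore constant on $V$, and $\LL^1(N)=T(r_0)-T(0)=0$. This proves \eqref{eq:meets}.

\emph{Step 3. Conclusion.} Fix a countable family $\mathcal F\subset\con_c^\infty(\Omega)$ with the following property: for all $a\in\Omega$ and $b\in\R^3\setminus\{a\}$, some $\phi\in\mathcal F$ equals $1$ near $a$ and $0$ near $b$.

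Let $z\in Z_y$, with preimages $a\ne b$. Since $y$ is injective outside $\Omega$, we may assume that $a\in\Omega$. Choose $\phi\in\mathcal F$ and open balls $V_a\ni a$, $V_b\ni b$ with $\phi=1$ on $V_a$ and $\phi=0$ on $V_b$. Then
\[
v_\phi=1\ \text{ on }y(V_a)\setminus Z_y,\qquad v_\phi=0\ \text{ on }y(V_b)\setminus Z_y .
\]
Recall that $\LL^3(Z_y)=0$. By Step 2, for a.e.\ small $r$ both sets meet $\partial B_r(z)$ in positive $\HH^2$-measure. The essential oscillation of $v_\phi$ on such a sphere is at least $1$. Integrating \ref{S2} in $r$, we find
\[
\int_{B_r(z)}|\nabla v_\phi|^m\dd\LL^3\ge c(m)\,r^{3-m}\ge c(m)\,r\qquad\text{for all small }r>0 .
\]
By Step 1 and \ref{S3}, the set of points $z$ with this property is $\HH^1$-null for each $\phi$. As $\mathcal F$ is countable, $\HH^1(Z_y)=0$.
\end{proof}

\subsection{Proof of the main results}
We abbreviate $H:=|\cof\nabla y|$ and $\delta:=\det\nabla y$. By Young's inequality,
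\begin{equation}\label{eq:young}
E_m=H^m\delta^{1-m}\le1+H^\alpha+\delta^{-s}\qquad\text{whenever }\alpha>0\text{ and }\frac m\alpha+\frac{m-1}s\le1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $j$ so large that Proposition \ref{prop:collapse} applies and the right-hand side of \eqref{eq:small} is at most $\frac1L$. Put $\Omega:=\Omega_j$ and $y_0:=y_0^j$. By Lemma \ref{lem:data}, these data have the required form.

Let $y\in\Ad$ with $\En[y;\Omega]\le L$. Proposition \ref{prop:collapse} gives \ref{it:a}, and then Proposition \ref{prop:length} gives
\begin{equation}\label{eq:not}
E_m\notin\leb^1_\loc(\Omega)\qquad\text{for every }m\in(2,3).
\end{equation}
We also record from \eqref{eq:growth} that $|\nabla y|^p$, $H^q$ and $\delta^{-s}$ belong to $\leb^1(\Omega)$.

On \ref{it:b}. If $\delta$ were bounded away from zero on each compact subset of $\Omega$, then $E_m$ would be locally integrable for $2<m<\min\{q,3\}$. This contradicts \eqref{eq:not}.

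On \ref{it:c}. The function $W_0$ is non-negative and convex along rank-one lines. Hence
\[
|\partial_{F_{il}}W_0(F)|\le\max_\pm W_0(F\pm e_i\otimes e_l).
\]
We have $|\cof(F\pm e_i\otimes e_l)|\le|\cof F|+C|F|$ and $q\le p$. So \eqref{eq:growth} gives $|\D W_0(F)|\le C(1+|F|^p+|\cof F|^q)$, and therefore $\D W_0(\nabla y)\in\leb^1(\Omega)$.

Next, fix $\kappa>1$ with $\Lambda\kappa^{-s}\le\frac\lambda2$. By convexity and \eqref{eq:growth}, there are $c,t_0>0$ such that
\[
-h'(t)\ge\frac{h(t)-h(\kappa t)}{(\kappa-1)t}\ge c\,t^{-s-1}\qquad\text{for }0<t<t_0 .
\]
Now suppose that
\[
\D W(\nabla y)=\D W_0(\nabla y)+h'(\delta)\cof\nabla y
\]
is locally integrable. Then so is $P:=H\delta^{-s-1}$. Indeed, $cP\le|h'(\delta)|H$ on $\{\delta<t_0\}$, and $P\le t_0^{-s-1}H$ elsewhere. For $2<m<s+2$, put
\[
\theta:=\frac{m-1}{s+1}\in(0,1),\qquad\beta:=\frac{m-\theta}{1-\theta}.
\]
Then $E_m=P^\theta(H^\beta)^{1-\theta}\le P+H^\beta$. As $m\searrow2$, we have $\beta\to2+\frac1s$, and this is less than $q$ by assumption. Thus $E_m\in\leb^1_\loc(\Omega)$ for $m$ close to $2$, contradicting \eqref{eq:not}.

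On \ref{it:d}. Suppose that $y\in\sob^{1,r}_\loc$ with $r>\frac{4s}{s-1}$, that is, $\frac4r+\frac1s<1$. Since $H\le|\nabla y|^2$, we have $H^{r/2}\in\leb^1_\loc(\Omega)$. For $m$ close to $2$, \eqref{eq:young} applies with $\alpha=\frac r2$ and again contradicts \eqref{eq:not}.

Finally, every minimizer has energy at most $\frac1L<L$. If the integrals in \eqref{eq:EL} exist for all $\varphi$, then test maps that equal $x_le_i$ on a given compact set show that $\D W(\nabla y)\in\leb^1_\loc(\Omega)$. So \ref{it:c} excludes \eqref{eq:EL}, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:lav} and \ref{cor:sharp}]
Corollary \ref{cor:lav} follows from \ref{it:a}, \ref{it:d} and $y_0\in\Ad$. In Corollary \ref{cor:sharp} we have $\frac2p+\frac1s<1$. For $m$ close to $2$, \eqref{eq:young} with $\alpha=p$ gives $E_m\in\leb^1(\Omega)$ for every $y\in\Ad$, and Proposition \ref{prop:length} applies.
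\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:any}]
Rotations act on $\mathcal O$ by the linear isometries $(A,B,t)\mapsto(R_1AR_2,R_1BR_2,t)$, and this action is compatible with $F\mapsto(F,\cof F,\det F)$. After averaging, we may assume that $G$ has those rotational invariances that $W_*$ has. Extended by $+\infty$, the function $G$ is convex and lower semicontinuous on $\R^{19}$.

As in \cite{Gm26}, we restrict the Fenchel conjugate $G^*$ to a bounded convex set and conjugate back. For $\varrho>0$, let
\[
G_\varrho(\xi):=\sup_{|\sigma|\le\varrho}\big(\sigma\cdot\xi-G^*(\sigma)\big)=\min_{\eta\in\mathcal O}\big(G(\eta)+\varrho|\xi-\eta|\big),\qquad\xi\in\R^{19};
\]
see \cite[Theorem 16.4]{Ro70} for the second identity. Then $G_\varrho$ is non-negative, convex and $\varrho$-Lipschitz, and it has the invariances of $G$. It agrees with $G$ wherever $|\nabla G|\le\varrho$. If $\eta$ attains the minimum for $\xi$, then $G(\eta+\cdot)+\varrho|\xi-\eta|$ touches $G_\varrho(\xi+\cdot)$ from above at $0$. So the convex function $G_\varrho$ is differentiable everywhere, and hence of class $\con^1$. Now put
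\begin{align*}
W_0(F)&:=G_\varrho(F,\cof F,\det F)+(|F|^2-\varrho^2)_+^3,\\
h(t)&:=(t^{-5/8}-\varrho)_+^2 .
\end{align*}
Since $|\cof F|^3\le|F|^6$, the energy $W:=W_0+h\circ\det$ is of type $(6,3,\frac54)$. It has the required invariances, and it equals $W_*$ on $\mathcal K$ once $\varrho$ is large. Finally, $1=\frac1{q-2}<\frac54<\frac32=\frac p{p-2}$, so that all parts of Theorem \ref{thm:main} apply.
\end{proof}

We close with a comment on the class of competitors.

\begin{remark}
The proof uses that $\Ad$ contains maps that are injective almost everywhere but are not limits of homeomorphisms. This is a difference from the planar theory, where monotone Sobolev maps can be approximated by homeomorphisms, see Iwaniec and Onninen \cite{IO16}. One may instead minimize \eqref{eq:energy} over the weak limits of homeomorphisms. Theorem \ref{thm:main} does not decide whether minimizers in that smaller class satisfy \eqref{eq:EL}.
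\end{remark}

\end{document}
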